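\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm d}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathbf M}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\Cf}{\mathrm{Conf}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{conjecture}[proposition]{Conjecture}
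\numberwithin{equation}{section}

\title{Coalescing loop-erased walks, the spanning tree web distance and conformal invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Loop-erased random walks on the square lattice merge into the uniform spanning tree.
We let a path follow this tree towards the root for free and charge one unit for every other step.
The resulting directed metric is the isotropic counterpart of the random walk web distance.
We prove that at mesh $\delta$, after division by $\frac3\pi\log\frac1\delta$, it converges in the epigraph sense.
The limit is a conformally invariant directed metric, and it is a function of the continuum tree.
The conformal radius of the complement of a ball has an explicit law.
Two fixed points are at distance $(\frac3{4\pi^2}+o(1))\log^2\frac1\delta$.
\end{abstract}

\section{Introduction}

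\subsection{The spanning tree web distance}

Let $\Omega\subset\C$ be a bounded domain whose boundary is a smooth Jordan curve, and let $\Omega_\delta=\Omega\cap\delta\Z^2$.
Glue the vertices outside $\Omega$ into a single vertex, the root.
Let $T_\delta$ be a uniform spanning tree of the resulting graph, with every edge directed towards the root.
The directed path from $x$ to the root is the \emph{branch} of $x$.
By Wilson's algorithm~\cite{W96}, the branches are coalescing loop-erased random walks.

\begin{definition}
A step from a vertex $x$ is free if it is the first step of the branch of $x$. Every other step is a jump.
The spanning tree web distance $D^\ST_\delta(x,y)$ is the least number of jumps in a path from $x$ to $y$.
Paths may pass through the root.
\end{definition}

The function $D^\ST_\delta$ is a directed metric: it vanishes on the diagonal and satisfies the triangle inequality, but it is not symmetric.
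The ball of radius $0$ around $x$ is the branch of $x$.
The ball of radius $k+1$ arises from that of radius $k$ by adding the branches of all its neighbours.
We call this operation a \emph{round}.

On the directed square lattice walks make no loops, and Wilson's algorithm produces coalescing simple random walks.
The same definition then gives the random walk web distance of Vet\H o and Vir\'ag~\cite{VV}.
They proved that it converges to the integer-valued Brownian web distance and has Airy fluctuations in sloped directions.
Convergence to the directed landscape was obtained in~\cite{DZ24}, and the $0:1:2$ class was developed further in~\cite{RVV26}.
All of this relies on a time direction. In the present paper there is none.

\subsection{The conformal web distance}

Lawler, Schramm and Werner~\cite{LSW04} showed that $T_\delta$ converges to a conformally invariant continuum tree $\T$ with $\SLE_2$ branches.
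In the Brownian web, jumps take place where a path touches a dual path.
The tree $\T$ has no such points, since its trunk is disjoint from the dual trunk~\cite{S00}.
So a limiting distance cannot be defined by counting jumps in $\T$.
It turns out that the count diverges logarithmically, and that $\T$ still determines its first order.

Set $D^\ST_\delta=\infty$ off the lattice.
Functions $f_\delta$ on $\Omega^2$ converge to $f$ \emph{in the epigraph sense} if $\liminf f_\delta(z_\delta)\ge f(z)$ whenever $z_\delta\to z\in\Omega^2$, and every $z$ has an approximating sequence with $f_\delta(z_\delta)\to f(z)$.
This is convergence of the epigraphs in the Fell topology, which is compact and metrizable. Let
\begin{equation}
a_\delta=\frac3\pi\log\frac1\delta.
\end{equation}

\begin{theorem}\label{thm:main}
There is a lower semicontinuous function $D^\Cf:\Omega^2\to[0,\infty]$, measurable with respect to $\T$, such that
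\begin{equation}
\left(T_\delta,\;D^\ST_\delta/a_\delta\right)\to\left(\T,\;D^\Cf\right)
\end{equation}
in law as $\delta\to0$, with the second coordinate converging in the epigraph sense.
Almost surely $D^\Cf$ is a directed metric on $\Omega$.
If $\varphi$ is a conformal map from $\Omega$ onto another smooth Jordan domain,
then the metric associated with $\varphi(\T)$ is almost surely $D^\Cf(\varphi^{-1}(\cdot),\varphi^{-1}(\cdot))$.
\end{theorem}

We call $D^\Cf$ the \emph{conformal web distance}.
Its closest relative is the conformally invariant metric on the loops of $\CLE_4$, which also just fail to touch.
The balls of that metric are described by the uniform exploration of Werner and Wu~\cite{WW13}.
Kammerer, Kavvadias, Miller and Tian~\cite{KKMT1,KKMT3} recently constructed it from the graph distances of $\CLE_\kappa$ as $\kappa\downarrow4$ and proved its uniqueness.
A related metric for the free field on a metric graph was introduced in~\cite{LW18}.
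Borga, Gwynne and Wang~\cite{BGW26} study a different directed distance on random planar maps with a spanning tree; it grows polynomially.

The proof of Theorem~\ref{thm:main} has two parts.
First we show that a round has the same effect in every simply connected lattice domain, however rough:
it lowers the effective resistance from an interior point to the boundary by $(1+o(1))/a_\delta$ on average.
The factor $3$ in $a_\delta$ comes from a symmetry between three random walk paths, a variant of Fomin's switching argument~\cite{F01}.
The logarithm has a universal coefficient because harmonic measure has dimension one, which is Makarov's theorem~\cite{M85}; see~\cite{L93} for a lattice version.
Then we compare the balls with a Poissonian exploration of the same tree that is visibly conformally invariant.
We show that the union of the two growing sets grows no faster than either of them, so they must agree in the limit.

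\subsection{Balls and distances between points}

The balls of the limit can be described by an exact formula.
For fixed $x\ne o$ in $\Omega$ let $\mathcal B_t=\{y:D^\Cf(x,y)\le t\}$,
and let $r_t$ be the conformal radius, seen from $o$, of the component of $o$ in $\Omega\setminus\mathcal B_t$.

\begin{theorem}\label{thm:balls}
Almost surely $\mathcal B_0$ is the branch of $x$. The process $\log(r_0/r_t)$ is a subordinator, and for $\lambda>0$
\begin{equation}\label{laplace}
\E\,(r_t/r_0)^\lambda=e^{-t\Psi(\lambda)},\qquad
\Psi(\lambda)=2\sqrt{4\lambda-1}\,\coth\left(\frac\pi2\sqrt{4\lambda-1}\right).
\end{equation}
\end{theorem}

For $\lambda\le1/4$ the formula is read by analytic continuation.
The subordinator is finite and strictly increasing.
Hence, in contrast with the Brownian web distance, the values of $D^\Cf$ are not discrete.
As in the Brownian web, the distance from $x$ to an open set is finite while the distance to a fixed point is infinite.
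On the lattice the latter has the following asymptotics, to be compared with the order $\log n$ of the horizontal distance in~\cite{VV}.

\begin{theorem}\label{thm:points}
Let $x\ne y$ be points of $\Omega$, replaced by nearest vertices of $\Omega_\delta$. As $\delta\to0$,
\begin{equation}
\frac{D^\ST_\delta(x,y)}{\log^2(1/\delta)}\to\frac3{4\pi^2}\qquad\mbox{in probability.}
\end{equation}
\end{theorem}

The variance of the subordinator suggests the next order, which we do not prove.

\begin{conjecture}
The variable $(D^\ST_\delta(x,y)-\E D^\ST_\delta(x,y))/\log^{3/2}(1/\delta)$ converges in law to a centered Gaussian with variance $3/(2\pi^4)$.
\end{conjecture}

Section~\ref{s:tree} collects the facts that we use about the tree.
Section~\ref{s:growth} states the estimate for one round and compares the balls with the Poissonian exploration.
Theorem~\ref{thm:main} is proved in Section~\ref{s:conv}, and Theorems~\ref{thm:balls} and~\ref{thm:points} in Section~\ref{s:exact}.
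The proof of the estimate for one round is given last, in Section~\ref{s:round}.

\section{The spanning tree and its scaling limit}\label{s:tree}

\subsection{Lattice domains}

A \emph{lattice domain} is a finite set $U\subset\Z^2$ such that $U$ and $U^c$ are connected.
We identify it with the Jordan domain formed by the unit squares centered at its vertices.
It comes with a base point $o\in U$.
Let $n=\dist(o,U^c)$, and let $\psi:U\to\D$ be the conformal map with $\psi(o)=0$ and $\psi'(o)>0$.
\emph{All limits and error terms as $n\to\infty$ are uniform in $U$ and $o$.}
The letters $c,C$ denote positive constants.

Let $S$ be a simple random walk from $o$, stopped when it leaves $U$, and let $\tau_R$ be its hitting time of a set $R$.
Let $G(x)$ be one quarter of its expected number of visits to $x\in U$.
Thus $-\Delta G=\mathbf 1_o$ in $U$, where $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$.
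A boundary edge $u$ has an endpoint $u^+\in U$, and $h(u)=G(u^+)$ is the probability that $S$ exits through $u$.
An \emph{excursion} $\omega$ is a path that enters $U$ through a boundary edge and stops when it first leaves $U$.
The excursion measure $\mu$ is the sum over $u$ of the laws of the walks that enter through $u$.
It is invariant under time reversal.

We use the following known results.

\begin{enumerate}
\item[(F1)] (Beurling estimate, see~\cite{LL10}.)
A walk started within distance $r$ of $U^c$ travels distance $R$ before leaving $U$ with probability at most $C(r/R)^{1/2}$.
The same bound holds for the probability that a walk started at distance $R$ from a point of $U^c$ comes within distance $r$ of it.
Consequently $G(x)\le C(\dist(x,U^c)/n)^{1/2}$ if $\dist(x,U^c)\le n/2$.
With Donsker's theorem it also follows that the $\psi$-image of a walk converges to Brownian motion in $\D$, up to a time change.

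\item[(F2)] (\cite[Theorems 1.1 and 1.2]{KL05}.)
As $n\to\infty$ we have $G(o)=\frac1{2\pi}\log(1/\psi'(o))+\mathrm{const}+o(1)$, and
$G\wedge1-(\frac1{2\pi}\log\frac1{|\psi|})\wedge1\to0$ uniformly.
The $\mu$-mass of the excursions between the preimages of two disjoint closed arcs $I,J\subset\partial\D$ converges to
$\int_I\int_J\frac{\d\alpha\,\d\beta}{2\pi(1-\cos(\alpha-\beta))}$.

\item[(F3)] (\cite[Theorem 3.9]{LSW04}.)
The $\psi$-image of the branch of $o$ converges in law to radial $\SLE_2$ with a uniform boundary point.
By Wilson's algorithm and (F1), if $\psi(x_i)\to w_i\in\D$ for $i=1,\dots,k$,
then the images of the branches of the $x_i$ converge jointly in the Hausdorff metric, and the limit depends only on the $w_i$.

\item[(F4)] (Schramm's finiteness lemma, \cite[Theorem 11.1(i)]{S00}, see also \cite[Lemma 4.18]{BLR20}.)
Let $A\subset\D$ be compact, let $A'$ be a neighbourhood of $A$ and let $\kappa>0$.
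If $Z$ is a fine enough finite net of $A'$ and $n$ is large, then with probability at least $1-\kappa$
every branch started in $\psi^{-1}(A)$ joins a branch started in $\psi^{-1}(Z)$ before its image has travelled distance $\kappa$.

\item[(F5)] (\cite[Theorem 11.1(ii)]{S00}.)
The trunk of the free spanning tree of a disk does not touch the boundary in the scaling limit.
That is, the probability that some path of the free tree with both ends in a fixed compact set comes within distance $\beta$ of the boundary tends to $0$ as $\delta\to0$ and then $\beta\to0$.
\end{enumerate}

The continuum tree $\T$ in $\Omega$ is the family of limiting branches of the rational points, and $T_\delta\to\T$ means that each of these branches converges.
By (F1) and Wilson's algorithm, the branches of two nearby points merge after a short distance with high probability.
So the branch of any fixed point is a function of $\T$.
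The same holds for a point chosen using finitely many other branches and independent randomness.

\begin{lemma}\label{lem:boundary}
The probability that some branch started in $\{|\psi|>1-\beta\}$ meets $\{|\psi|\le1/2\}$ tends to $0$ as $n\to\infty$ and then $\beta\to0$.
\end{lemma}

\begin{proof}
First let $U$ be a lattice disk, and replace $1/2$ by $2/3$.
Take an edge of such a branch near $\{|\psi|\le2/3\}$.
The dual tree path between the two adjacent faces surrounds the starting point of the branch, so it comes close to the boundary.
The dual tree is free, and (F5) applies.

For general $U$, a branch from $\{|\psi|>1-\beta/3\}$ to $\{|\psi|\le1/2\}$ crosses the compact annulus $\{1-\beta/2\le|\psi|\le1-\beta/3\}$.
By (F4), up to an arbitrarily small probability, one of finitely many fixed branches started in $\{|\psi|>1-\beta\}$ then meets $\{|\psi|\le1/2\}$.
By (F3) this probability is asymptotically bounded by the one in the disk.
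\end{proof}

\subsection{Explored sets}

An \emph{explored set} $Q$ is the union of $U^c$ and of the branches of vertices chosen one after another,
each choice depending only on the branches found so far and on independent randomness.
By Wilson's algorithm, given this history, the rest of the tree is the wired uniform spanning tree of $U\setminus Q$.
The component of $o$ in $U\setminus Q$ is a lattice domain, unless $o\in Q$.
Balls are explored sets, and so is the union of two explored sets.

For any $R\supset U^c$ let $G_R$ be the function $G$ for the walk stopped on $R$, and define
\begin{equation}
\capa(R)=G(o)-G_R(o).
\end{equation}
This is the drop in effective resistance.
It increases with $R$, and by (F2) it is close to $\frac1{2\pi}$ times the drop in log conformal radius.
Resistance was used to bound passage times in~\cite{LPP99}. For branches there is an exact formula.

Consider the spanning forests of the wired graph with two components, one containing the root and the other, called $\mathcal C$, containing $o$.
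Let $\M$ give each of them the mass that $\P$ gives to a single spanning tree.
By the matrix-tree theorem, $\M$ has total mass $G(o)$ and $\M(x\in\mathcal C)=G(x)$.

\begin{lemma}\label{lem:forest}
Let $Q$ be the union of $U^c$ and the branches of the vertices in a fixed set $A$. Then
$\E\capa(Q)=\M(\mathcal C\cap A\ne\emptyset)$.
In particular, the branch of $x$ has expected capacity $G(x)$.
\end{lemma}

\begin{proof}
Given the branches of $A$, the value $G_Q(o)$ is the number of two-component forests containing them divided by the number of trees containing them.
Summing over the possible branches gives $\E G_Q(o)=\M(\mathcal C\cap A=\emptyset)$.
\end{proof}

\section{Growth of the balls}\label{s:growth}

\subsection{One round}

For a set $A$ of boundary edges let $g(A)$ be the expected capacity of the union of $U^c$ and the branches of $u^+$, $u\in A$.
Lemma~\ref{lem:forest} gives $g(A)\le h(A)$.
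This bound loses a logarithmic factor, because a long branch is reached from many boundary edges.
Put $\ell=\log n$, and let $A^*$ be the set of boundary edges within distance $ne^{-\sqrt\ell}$ of $A$.

\begin{proposition}\label{prop:round}
As $n\to\infty$, uniformly in $A$,
\begin{equation}
\tfrac3\pi\,\ell\,g(A)\le h(A^*)+o(1).
\end{equation}
If $A$ is the set of all boundary edges, then $\frac3\pi\,\ell\,g(A)\to1$.
\end{proposition}

The proof is postponed to Section~\ref{s:round}.
Let $a$ be any number with $a/\ell\to3/\pi$.
Let $Q_t$ be the result of $\lfloor at\rfloor$ rounds started from $Q_0=U^c$,
except that we stop for good once the distance from $o$ falls below $n\ell^{-10}$.
Until then, each round adds $(1+o(1))/a$ to the expected capacity.
Stopping forces the capacity above $c\log\ell$, by (F2) and Koebe's theorem.
So Markov's inequality gives, for fixed $t$,
\begin{equation}\label{Qmean}
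\P(Q\mbox{ has stopped by time }t)\to0,\qquad\E\capa(Q_t)\to t.
\end{equation}

\subsection{A Poissonian exploration}

Fix a small $\eps>0$. For an explored set $V$ put
\begin{equation}
f_V=\min(G_V/\eps,1),\qquad\nu_V=-\Delta f_V\quad\mbox{on }V^c.
\end{equation}
The function $f_V$ is superharmonic off $V$, so $\nu_V\ge0$. The total mass of $\nu_V$ is at most $1/\eps$.
The \emph{$\eps$-exploration} $V_t$ starts from $V_0=U^c$ and adds the branch of each vertex $x$ at rate $\nu_{V_t}(x)$.
It is modelled on the uniform exploration of~\cite{WW13}.
When $\dist(o,V)$ is large the total rate equals $1/\eps$.
By (F2) and summation by parts, the image of $\eps\nu_V$ under the uniformizing map then converges to the uniform law on the circle of radius $e^{-2\pi\eps}$.

For $R\supset V$, Dynkin's formula gives
\begin{equation}\label{dynkin}
\sum_x\nu_V(x)G_R(x)=f_V(o)-\E f_V(S_{\tau_R})\le1.
\end{equation}
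Taking $R=V$ and using Lemma~\ref{lem:forest}, we see that $\capa(V_t)$ grows at mean rate $1$ as long as $o\notin V_t$. As before,
\begin{equation}\label{Vmean}
\P\left(\dist(o,V_t)<n\ell^{-10}\right)\to0,\qquad\E\capa(V_t)\le t,\qquad\E\capa(V_t)\to t.
\end{equation}

The next result says that the layer next to the boundary is hidden from $o$ after any fixed time.
Here and below the walk $S$ is independent of the tree and of the explorations.

\begin{proposition}\label{prop:fresh}
For all $\eta,t>0$,
\begin{equation}
\lim_{\eps\to0}\limsup_{n\to\infty}\sup_{s\le t}\P\left(S\mbox{ visits }\{G_{V_s}<\eps\}\mbox{ by time }\tau_{V_{s+\eta}}\right)=0.
\end{equation}
\end{proposition}

\begin{proof}
By the Markov property and \eqref{Vmean} we may take $s=0$.
We first claim that, for small $\eps$ and large $n$, if $\eps^2\le G(x)\le3\eps$,
then jumps of the exploration that at least halve $G(x)$ occur at rate at least $c\log(1/\eps)$.

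We work in the coordinate $\psi$, rotated so that $x$ lies on the positive axis, and use the invariance principle in (F1).
Let $r\in[\sqrt\eps,1/100]$ be dyadic.
Vertices $z$ with argument in $(r,2r)$ are chosen at rate at least $cr/\eps$.
With probability at least $c\eps/r$, the walk from $z$ stays in the annulus $\{r/2<|w-1|<3r\}$ and exits through the lower half of the circle.
Then the branch of $z$ and the radial segment from $z$ to the circle together separate $x$ from $o$.
The walk from $x$ comes within distance $\eps$ of this segment with probability at most $CG(x)/r$, and there $G\le C\eps$.
So the new value of $G(x)$ is at most $C\sqrt\eps\,G(x)$.
Each $r$ contributes a rate of at least $c$, and the claim follows.

The claim applies to the current domain at every time before $\eta$, outside an event of probability $o(1)$. Hence
\begin{equation}
\E G_{V_\eta}(x)\le3\eps^{1+c\eta}+\eps^2+o(1)\qquad\mbox{whenever }G(x)\le3\eps.
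\end{equation}
Let $f=\min(G/(2\eps),1)$. For large $n$ the measure $-\Delta f$ has mass $1/(2\eps)$ and is carried by $\{G\le3\eps\}$.
So \eqref{dynkin} yields $1-\E f(S_{\tau_{V_\eta}})\le C\eps^{c\eta}+\eps+o(1)$.
Finally, $f(S)$ is a supermartingale that starts from $1$ and is below $1/2$ on $\{G<\eps\}$.
The probability in question is therefore at most $2(1-\E f(S_{\tau_{V_\eta}}))$.
\end{proof}

\subsection{Comparison of the two growth processes}

We now run $Q$ and $V$ on the same tree.

\begin{proposition}\label{prop:compare}
For every $t$,
\begin{equation}
\lim_{\eps\to0}\limsup_{n\to\infty}\E\left|\capa(Q_t)-\capa(V_t)\right|=0.
\end{equation}
\end{proposition}

\begin{proof}
Both capacities are at most $\capa(Q_t\cup V_t)$. By \eqref{Qmean} and \eqref{Vmean} it is enough to show that
\begin{equation}\label{union}
\limsup_{\eps\to0}\limsup_{n\to\infty}\E\capa(Q_t\cup V_t)\le t.
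\end{equation}
We give $V$ a head start $\xi\in[0,1]$ and follow the explored set $W_s=Q_s\cup V_{s+\xi}$.
Let $R_s$ be the set of vertices within distance $n\ell^{-30}$ of $Q_s$.
We drop the time indices and condition on the history of $W$. Suppose first that $Q$ has not stopped.

A round of $Q$ acts on the component of $o$ in $W^c$ through the set $A$ of those boundary edges that lead to $Q$.
If $\dist(o,W)\ge n\ell^{-20}$, then the edges of $A^*$ lead to $R$.
By Proposition~\ref{prop:round}, the expected gain in $\capa(W)$ is at most
\begin{equation}\label{gainQ}
a^{-1}\left(\P(\tau_R\le\tau_V)+o(1)\right).
\end{equation}
If $\dist(o,W)<n\ell^{-20}$, then the gain is at most the harmonic measure of $A$, which is $O(\ell^{-5})$ by (F1). So \eqref{gainQ} holds in this case too.

By Lemma~\ref{lem:forest}, the jumps of $V$ increase $\capa(W)$ at mean rate $\sum_x\nu_V(x)G_W(x)$.
The maximum principle and (F1) give $G_W\le G_{R\cup V}+\max_RG_Q=G_{R\cup V}+o(1)$.
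By \eqref{dynkin} the rate is at most
\begin{equation}\label{gainV}
1-\P(\tau_R\le\tau_V)+\P\left(\tau_R\le\tau_V,\ G_V(S_{\tau_R})<\eps\right)+o(1).
\end{equation}
After $Q$ has stopped, the rate is at most $1$.

The event $\{\tau_R\le\tau_V\}$ decreases as $V$ grows.
So the main term of \eqref{gainQ} for a round is cancelled by the negative term of \eqref{gainV} during the preceding time interval of length $1/a$. We obtain
\begin{equation}\label{excess}
\E\capa(W_t)\le\xi+t+\int_0^t\P(I_{s,s+\xi})\,\d s+o(1),
\end{equation}
where
\begin{equation}
I_{s,s'}=\left\{\tau_{R_s}\le\tau_{V_{s'}},\ G_{V_{s'}}(S_{\tau_{R_s}})<\eps\right\}.
\end{equation}
Fix $s$ and all the randomness.
The first condition in $I_{s,s'}$ holds on an initial interval of times $s'$ and the second on a final interval.
Hence the set of $s'$ for which $I_{s,s'}$ occurs is an interval.
If it contains both $s'$ and $s'+\eta$, then $S$ visits $\{G_{V_{s'}}<\eps\}$ by time $\tau_{V_{s'+\eta}}$.
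Proposition~\ref{prop:fresh} thus gives
\begin{equation}
\limsup_{\eps\to0}\limsup_{n\to\infty}\sup_{s\le t}\int_0^{t+1}\P(I_{s,s'})\,\d s'\le\eta
\end{equation}
for every $\eta>0$.
Since $Q_t\cup V_t\subset W_t$, averaging \eqref{excess} over $\xi\in[0,\xi_0]$ bounds the left-hand side of \eqref{union} by $t+\xi_0$.
Letting $\xi_0\to0$ finishes the proof.
\end{proof}

\section{Convergence to the conformal web distance}\label{s:conv}

\subsection{Convergence of capacities}

The $\eps$-exploration has a continuum version.
Start from $\partial\Omega$ together with the branch of a point $x\neq o$.
At the times of a Poisson process of rate $1/\eps$, map the component of $o$ in the unexplored region to $\D$,
choose a uniform point on the circle of radius $e^{-2\pi\eps}$, and add the branch of its preimage.
Let $2\pi X^\eps_t$ be the drop in log conformal radius up to time $t$.
By conformal invariance, $X^\eps$ is a compound Poisson process whose law does not depend on the initial domain.

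Hausdorff convergence of explored sets implies Carath\'eodory convergence of the components of $o$.
So (F2), (F3) and induction on the number of jumps show that $\capa(V_t)\to X^\eps_t$ in law, for any sequence of lattice domains with $n\to\infty$.
For the component of $o$ in $\Omega_\delta$ minus the branch of $x$, the convergence holds jointly with $T_\delta\to\T$.
It also holds jointly for two explorations with independent clocks and choices.

\begin{proposition}\label{prop:cap}
As $\eps\to0$, the variable $X^\eps_t$ converges in $L^1$ to a function $X_t$ of $\T$.
For any sequence of lattice domains with $n\to\infty$ we have $\capa(Q_t)\to X_t$ in law.
For the ball of radius $a_\delta t$ around $x$ in $\Omega_\delta$, with capacity measured relative to the ball of radius $0$, the convergence is joint with $T_\delta\to\T$.
\end{proposition}

\begin{proof}
Let $X^\eps_t$ and $\wt X^{\eps'}_t$ come from explorations that are conditionally independent given $\T$.
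By Proposition~\ref{prop:compare}, their lattice versions are both close to $\capa(Q_t)$.
Fatou's lemma gives $\E|X^\eps_t-\wt X^{\eps'}_t|\to0$ as $\eps,\eps'\to0$, and Jensen's inequality gives
\begin{equation}
\E\left|X^\eps_t-\E[X^{\eps'}_t\,|\,\T]\right|\to0.
\end{equation}
Therefore $\E[X^\eps_t\,|\,\T]$ is Cauchy in $L^1$, and $X^\eps_t$ has the same limit.
The other statements follow from Proposition~\ref{prop:compare}. The stopping rule can be ignored by \eqref{Qmean}.
\end{proof}

\subsection{Convergence of the metric}

We regard explored sets in $\Omega_\delta$ as compact subsets of $\overline\Omega$ containing $\partial\Omega$, and write $d_H$ for the Hausdorff distance.
Let $Q[t]$ be the result of $\lfloor a_\delta t\rfloor$ rounds started from $Q$.
Let $Q(A)$ be the explored set formed by the branches of $A$, so that $Q(A)[t]$ is the ball of radius $a_\delta t$ around $A$.
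Let $Q^\eta$ be obtained from $Q$ by adding the branches of all vertices within distance $\eta$ of $Q$.

\begin{lemma}\label{lem:stable}
Let $Q$ be an explored set and let $\wt Q$ be obtained by exploring further.
If $d_H(Q,\wt Q)\to0$ in probability along a sequence $\delta\to0$, then so does $d_H(Q[t],\wt Q[t])$.
Moreover, $d_H(Q[t],Q^\eta[t])\to0$ in probability as $\delta\to0$ and then $\eta\to0$.
\end{lemma}

\begin{proof}
Fix $o$ and $\kappa>0$, and work on the event $\dist(o,Q)>\kappa$.
By (F1), $G_Q(o)-G_{\wt Q}(o)\to0$.
Let $Y$ and $\wt Y$ be the capacities gained by $Q$ and $\wt Q$ during the rounds.
Since $Q[t]\subset\wt Q[t]$, we have $\wt Y\ge Y-o(1)$.
By Proposition~\ref{prop:cap}, $Y$ and $\wt Y$ have the same limit law on this event, so $\wt Y-Y\to0$ in probability.
Thus $G_{Q[t]}(o)-G_{\wt Q[t]}(o)\to0$ there.

Suppose that a point of $\wt Q[t]$ is at distance more than $2\kappa$ from $Q[t]$.
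Take $o$ within distance $\kappa/100$ of it, from a fixed finite net.
By Koebe's theorem and (F2), the last difference is then at least $c$. This proves the first statement.

Lemma~\ref{lem:boundary}, applied in the component of each point of a finite net, shows that $d_H(Q,Q^\eta)\to0$ in probability as $\delta\to0$ and then $\eta\to0$.
The first statement holds along arbitrary sequences, so it extends to iterated limits by a diagonal argument.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a coupling in which $T_\delta\to\T$ almost surely.
The limits in Proposition~\ref{prop:cap} are functions of $\T$, so in this coupling they hold in probability.
Any sequence $\delta\to0$ has a subsequence along which the conformal radius of $\Omega\setminus Q(x)[t]$ from $o$
converges almost surely for all rational $x\ne o$ and $t$.
The conformal radius is within a factor $4$ of the distance from $o$ to the set.
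Hence the limiting radii determine the Hausdorff limit points of $Q(x)[t]$.
So $Q(x)[t]$ converges to a compact set $B_t(x)$, which is a function of $\T$. Define
\begin{equation}
\begin{aligned}
\Lambda_t&=\mbox{the closure in $\Omega^2$ of }\{(x,y)\in\Omega^2:x\mbox{ rational},\ y\in B_t(x)\},\\
D^\Cf(x,y)&=\inf\{t\ge0\mbox{ rational}:(x,y)\in\Lambda_t\}.
\end{aligned}
\end{equation}
The sublevel sets of $D^\Cf$ are intersections of closed sets, so it is lower semicontinuous. It vanishes on the diagonal.

Every point of $\Lambda_t$ is a limit of points of $\{D^\ST_\delta\le a_\delta t\}$.
For the converse, let $A\subset A'$ be distinct concentric rational disks in $\Omega$.
By (F4), the sets $Q(Z)$ and $Q(Z\cup A)$ are close with high probability when $Z$ is a fine rational net of $A'$.
By Lemma~\ref{lem:stable}, so are $Q(Z)[t]$ and $Q(Z\cup A)[t]$.
Along a further subsequence we conclude that, almost surely, for all such $A,A'$ and all rational $t$,
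every limit point of $Q(A)[t]$ lies in the closure of the union of the sets $B_t(z)$ over rational $z\in A'$.
Shrinking the disks shows that every limit point of $\{D^\ST_\delta\le a_\delta t\}$ in $\Omega^2$ lies in $\Lambda_t$.
Convergence of these sublevel sets for all rational $t$ implies epigraph convergence.
As the original sequence was arbitrary, $D^\ST_\delta/a_\delta\to D^\Cf$ in probability.

The rational points can be replaced by any countable dense set in this argument, and the limit stays the same.
The continuum $\eps$-exploration commutes with conformal maps, hence so do the sets $B_t(x)$.
These two facts give conformal invariance.

It remains to prove the triangle inequality. We stay on a subsequence with almost sure epigraph convergence.
By Lemma~\ref{lem:stable} and Fatou's lemma, almost surely for all rational $s,t$ and all rational disks $A$, the set $Q=Q(A)[s]$ satisfies
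\begin{equation}\label{triangle}
\lim_{\eta\to0}\liminf_{\delta\to0}d_H(Q[t],Q^\eta[t])=0.
\end{equation}
Suppose that $D^\Cf(x,y)<s$ and $D^\Cf(y,z)<t$, and let $x$ be in the interior of $A$.
Then $y$ is a limit of points of $Q$, and there are $y_\delta\to y$ and $z_\delta\to z$ with $D^\ST_\delta(y_\delta,z_\delta)\le a_\delta t$.
For every $\eta$ we have $z_\delta\in Q^\eta[t]$ when $\delta$ is small.
By \eqref{triangle}, $z$ is a limit point of $Q[t]\subset Q(A)[s+t]$.
Shrinking $A$ gives $D^\Cf(x,z)\le s+t$.
\end{proof}

\section{Balls and distances between points}\label{s:exact}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
We begin with the law of $X$.
Let $Z_\eps$ be the drop in log conformal radius, seen from $0$, caused by the branch of $e^{-2\pi\eps}$ in $\D$.
The Laplace exponent of $2\pi X^\eps$ is $\eps^{-1}\E(1-e^{-\lambda Z_\eps})$.
By Lemma~\ref{lem:forest} and Fatou's lemma,
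\begin{equation}\label{meanbound}
\eps^{-1}\E Z_\eps\le2\pi.
\end{equation}
The endpoint $e^{i\alpha}$ of this branch has density $(1+o(1))\eps/(1-\cos\alpha)$.
Given $\alpha$, the branch is a radial $\SLE_2$ from $e^{i\alpha}$ to $e^{-2\pi\eps}$.
Stopped when it reaches a fixed neighbourhood of $1$, it converges as $\eps\to0$ to the similarly stopped chordal $\SLE_2$ from $e^{i\alpha}$ to $1$, see~\cite{SW05}.
Let $\Pi$ be the distribution of the drop in log conformal radius caused by the full chordal curve, when $\alpha$ is chosen according to $\d\alpha/(1-\cos\alpha)$.
For every continuous increasing $\Phi\ge0$, Fatou's lemma gives
\begin{equation}\label{fatou}
\liminf_{\eps\to0}\eps^{-1}\E\Phi(Z_\eps)\ge\int\Phi\,\d\Pi.
\end{equation}

We compute $\Pi$ by the method of~\cite{SSW09}.
Parametrize the chordal curve by log conformal radius.
The angle between its tip and its target is then a diffusion on $(0,2\pi)$ with generator $\partial_\alpha^2-\cot(\alpha/2)\partial_\alpha$,
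and the drop is the exit time of this diffusion~\cite{SW05}.
The Laplace transform $F(\alpha)$ of the drop therefore solves
$F''-\cot(\alpha/2)F'=\lambda F$ with $F(0)=F(2\pi)=1$.
With $k=\sqrt{\lambda-1/4}$ the solution is
\begin{equation}
F=\chi\cos\frac\alpha2-2\chi'\sin\frac\alpha2,\qquad\chi(\alpha)=\frac{\sinh(k(\pi-\alpha))}{\sinh(k\pi)}.
\end{equation}
Indeed, $F'=-2\lambda\chi\sin\frac\alpha2$ and $F/\sin^2\frac\alpha2=-2(\chi/\sin\frac\alpha2)'$. The second identity also gives
\begin{equation}
\int(1-e^{-\lambda z})\,\Pi(\d z)=\int_0^{2\pi}\frac{1-F(\alpha)}{1-\cos\alpha}\,\d\alpha
=\left[\frac{\chi(\alpha)-\cos\frac\alpha2}{\sin\frac\alpha2}\right]_0^{2\pi}=4k\coth(k\pi)=\Psi(\lambda).
\end{equation}
In particular $\int z\,\Pi(\d z)=\Psi'(0)=2\pi$.
Apply \eqref{fatou} to $1-e^{-\lambda z}$ and to $\lambda z-1+e^{-\lambda z}$.
These functions add up to $\lambda z$, so \eqref{meanbound} forces convergence in both cases.
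Hence $2\pi X$ has the finite-dimensional distributions of a subordinator with exponent $\Psi$, and $\E X_t=t$.

The last statement of Lemma~\ref{lem:stable}, applied to $Q(x)$, shows that $\{y:(x,y)\in\Lambda_t\}=B_t(x)\cap\Omega$ almost surely for rational $t$.
Thus $\mathcal B_t$ is the intersection of these sets over rational times greater than $t$.
A subordinator has no fixed jumps, so $\log(r_0/r_t)$ is the right-continuous version of $2\pi X_t$.
Right-continuity at $0$, for all rational base points, shows that $\mathcal B_0$ is the branch of $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
Take $y$ as the base point, and let $\rho_k=G_Q(y)$ for the ball $Q$ of radius $k$ around $x$.
Then $D^\ST_\delta(x,y)$ is the first $k$ with $\rho_k=0$, and $\rho_0=\frac1{2\pi}\log\frac1\delta+O(1)$ in probability.
By Proposition~\ref{prop:round}, the conditional mean of $\rho_k-\rho_{k+1}$ is $(1+o(1))/(6\rho_k)$ as $\rho_k\to\infty$.
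So $\rho_k^2$ decreases by at least $1/7$ per round on average while it exceeds a constant.
Below that constant the lattice distance from $y$ to the ball is bounded, and so is the number of remaining rounds.
Hence the expected number of rounds left, starting from the value $\rho$, is at most $7\rho^2+C$.

Group the rounds into phases.
A phase that starts at the value $\rho$ consists of $\lfloor6\rho\rfloor$ rounds, unless the stopping rule of Section~\ref{s:growth} ends it earlier.
As $\rho\to\infty$, the conditional law of the drop during a phase converges to that of $X_1$ by Proposition~\ref{prop:cap}.
By \eqref{Qmean}, its conditional mean converges to $1=\E X_1$, and the probability of an early end tends to $0$.
In particular the drops are asymptotically uniformly integrable.
Fix $\kappa>0$. Truncation and Doob's inequality show that, in probability, the value after $i$ phases is $\rho_0-i+o(\rho_0)$ uniformly in $i\le(1-\kappa)\rho_0$,
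and that only $o(\rho_0)$ of these phases end early.
Together they contain $(3-3\kappa^2+o(1))\rho_0^2$ rounds.
The number of later rounds has conditional mean $O(\kappa^2\rho_0^2)$.
Letting $\kappa\to0$ gives $D^\ST_\delta(x,y)/\rho_0^2\to3$.
\end{proof}

\section{Proof of the estimate for one round}\label{s:round}

To prove Proposition~\ref{prop:round} we count the boundary edges from which the branch of $o$ can be reached.
The conditional mean of this count is an excursion mass, which we analyse one range of scales at a time.
In this section $B(z,r)$ is a Euclidean disk, and $\sigma(d)$ is the first time that $S$ is within distance $d$ of $U^c$.

\subsection{Excursion estimates}

\begin{lemma}\label{lem:crude}
\begin{enumerate}
\item[(a)] For $R\ge2r$, the excursions that meet both $B(z,r)$ and $B(z,R)^c$ have mass at most $C$.
If $r\ge1$ and $\dist(z,U^c)\le r$, they have mass at most $C(r/R)^{1/2}$.
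\item[(b)] Let the walk $S$ start at distance $d$ from $U^c$. For $0\le r<s\le\infty$ and $p\ge1$,
\begin{equation}
\big\|\mu(\omega\mbox{ meets }S,\ r<\diam\omega\le s)\big\|_p\le C_p\left(1+\log^+\frac{s\wedge d}{r\vee1}\right).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By reversibility we may assume that the visit to $B(z,r)$ comes first.
Decompose the excursion at the start $y$ of a crossing from $B(z,r)$ to $B(z,2r)^c$.
The pieces from the boundary to $y$ have total weight $4$, again by reversibility.
Summing over $y$ and over the crossings therefore gives at most the effective conductance of the annulus in $\Z^2$, which is bounded.
The rest of the excursion is a random walk, to which (F1) applies.

(b) An excursion with diameter in $(r,2r]$ stays within distance $2r$ of $U^c$.
Cover this region by the squares of a grid of mesh $r/10$. By (a), each square meets a bounded mass of such excursions.
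After entering one of these squares, the walk leaves $U$ within distance $Cr$ with probability at least $c$.
So the number of squares that it visits has an exponential tail, and each dyadic scale contributes $O(1)$ in $L^p$.
Excursions of bounded diameter are treated in the same way, with single vertices in place of squares.
By (F1), $\log^+(\diam S/d)$ has an exponential tail, so the scales between $d$ and $10\diam S$ contribute $O(1)$ in total.
By (a), so do the scales above these.
\end{proof}

Let $\theta_z(\omega)$ be the smaller of the harmonic measures, seen from $z$, of the two open boundary arcs between the ends of $\omega$.
By (F1) we can fix $K$ so that if $\dist(z,U^c)\ge K\diam\omega$, then $\theta_z(\omega)$ is the harmonic measure of the arc that $\omega$ cuts off from $z$.
In that case it is at most the probability that the walk from $z$ meets $\omega$.
The next lemma is the form of Makarov's theorem that we need.

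\begin{lemma}\label{lem:makarov}
As $r\to\infty$ and $s/r\to\infty$, uniformly in $U$ and in $z$ with $\dist(z,U^c)\ge Ks$,
\begin{equation}\label{makarov}
\int\theta_z(\omega)\,\mathbf 1\{r<\diam\omega\le s\}\,\mu(\d\omega)=\left(\frac2\pi+o(1)\right)\log\frac sr.
\end{equation}
\end{lemma}

\begin{proof}
Split $(r,s]$ into ranges of a large fixed ratio $L$ and a remainder, which contributes $O(\log L)$ by Lemma~\ref{lem:crude}(b).
It is then enough to treat $s=Lr$, with an error that is $o(\log L)$ as $r\to\infty$ and then $L\to\infty$.
The walk from $z$ cannot meet the excursions in \eqref{makarov} before time $\sigma(Ks+1)$.
By the Markov property we may assume that $Ks\le\dist(z,U^c)\le Ks+1$.

First we discard the excursions with $\theta_z\le L^{-10}$.
Those that meet $B(z,Ls)$ have mass at most $CL^4$ by Lemma~\ref{lem:crude}(a), so they contribute at most $CL^{-6}$.
The walk can meet the others only by travelling distance $Ls$.
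By (F1), Lemma~\ref{lem:crude}(b) and the Cauchy--Schwarz inequality, they contribute at most $CL^{-1/4}\log L$.

Now take $z$ as the base point and let $r\to\infty$.
Along a subsequence, $(\psi^{-1}-z)/s$ converges locally uniformly to a univalent function $\phi$ on $\D$ with $c\le|\phi'(0)|\le C$.
Cutting an excursion at one of its vertices gives two independent walks:
\begin{equation}\label{twowalks}
\mu(\d\omega)\sum_if(\omega_i)=4\sum_xf(x)\,(\P_x\otimes\P_x)(\d\omega)
\end{equation}
for every $f\ge0$ on $U$.
The Brownian excursion measure $\mu_\D$ satisfies the continuum version of this identity.
By Donsker's theorem and (F1), the distribution of the ends of $\psi(\omega)$ and of $\diam\omega/s$
converges to that of the ends of $\omega$ and of $\diam\phi(\omega)$ under $\mu_\D$, for excursions that spend a macroscopic time in a compact set.
For excursions with separated ends the total mass converges by (F2), so no mass is lost.
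It therefore remains to show that, uniformly in $\phi$,
\begin{equation}\label{contmak}
\int\theta\,\mathbf 1\{\theta>L^{-10},\ L^{-1}<\diam\phi(\omega)<1\}\,\mu_\D(\d\omega)=\frac2\pi\log L+o(\log L),
\end{equation}
and likewise with weak inequalities. Here $2\pi\theta$ is the angle between the ends of $\omega$.

Under $\theta\mu_\D$ the starting point $\zeta$ is uniform,
and $t=\log(1/\theta)$ has density $2\pi\theta^2/\sin^2(\pi\theta)$, which tends to $2/\pi$ as $t\to\infty$.
Put $w=(1-\theta)\zeta$.
Condition $t$ on lying in $[k,k+1]$ and $\zeta$ on lying in an arc of length $e^{-k}$.
Apply a M\"obius map that sends one possible value of $w$ to $0$.
The conditional law becomes dominated by a constant times $\mu_\D$ restricted to excursions with separated ends.
Under this law, $\diam\phi(\omega)/(\theta|\phi'(w)|)$ is tight in $(0,\infty)$, uniformly in $k$ and $\phi$.
Tightness at $0$ follows from Koebe's distortion theorem, and tightness at $\infty$ from the continuum versions of \eqref{twowalks} and (F1).
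Finally, Makarov's estimate~\cite[Theorem 8.9]{P92} gives
\begin{equation}
\int_{\partial\D}\left(\log\left|\phi'((1-\theta)\zeta)/\phi'(0)\right|\right)^2|\d\zeta|\le Ct.
\end{equation}
So for $t\in[k,k+1]$ the variable $(\log\diam\phi(\omega)+t)/\sqrt k$ is tight, uniformly in $k\ge1$ and $\phi$.
Up to a mass $o(\log L)$, the event in \eqref{contmak} is thus the event $t<\log L$.
\end{proof}

\subsection{Excursions that meet the branch of the base point}

Let $\gamma$ be the branch of $o$, realized as the loop-erasure of $S$, and let $e$ be its last edge.
Let $\Gamma$ be the segment from $o$ to a nearest boundary point $q$.
Order the boundary edges counterclockwise, starting from $q$.
We use two geometric facts.
A point of $\Gamma$ at distance $r$ from the boundary is at distance $r$ from $q$.
A path between boundary edges $u<v$ that avoids $\Gamma$ meets every path from $o$ to an edge between $u$ and $v$.

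Put $r_1=ne^{-\sqrt\ell}$ and define
\begin{equation}
\begin{aligned}
H&=\mu(\omega\mbox{ starts at an edge after }e\mbox{ and meets }\gamma),\\
H'&=\mu(\omega\mbox{ starts at an edge after }e,\mbox{ meets }\gamma\mbox{ and stays in }B(e,r_1)).
\end{aligned}
\end{equation}
Meeting always refers to vertices of $U$. Lemma~\ref{lem:crude}(b) gives $\E H^2\le C\ell^2$.

\begin{lemma}\label{lem:conc}
For every $\kappa>0$, with probability $1-O(\ell^{-10})$,
\begin{equation}
(1-\kappa)\tfrac3\pi\ell\le H'\le H\le(1+\kappa)\tfrac3\pi\ell.
\end{equation}
\end{lemma}

\begin{proof}
Let $b=\exp(\ell^{1/4})$, $m=\lfloor\sqrt\ell\rfloor$ and $d_j=ne^{-j\sqrt\ell}$.
Let $\F_j$ be generated by $S$ up to time $\sigma(d_j)$.
For $3\le j<m$ let $J_j=(b^5d_{j+1},b^{-2}d_j]$, and let $Y_j$ be the part of $H$ that comes from excursions with diameter in $J_j$.
Lemma~\ref{lem:crude}(b) gives
\begin{equation}\label{Lp}
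\|Y_j\|_p\le C_p\ell^{1/2},\qquad\Big\|H-\sum_jY_j\Big\|_p\le C_p\ell^{3/4}.
\end{equation}
By (F1), with probability $1-O(e^{-\sqrt\ell})$ the walk moves less than $r_1/4$ after time $\sigma(d_3)$, and then $H'\ge\sum_jY_j$.
So it is enough to prove the concentration of $\sum_jY_j$.

\emph{Step 1: the conditional mean.}
Let $z_j=S_{\sigma(d_j)}$. We show that on the event $|z_j-q|\ge bd_j$,
\begin{equation}\label{condmean}
\E[Y_j\,|\,\F_j]=\left(\tfrac3\pi+o(1)\right)\sqrt\ell.
\end{equation}
By (F1), this event holds for all $j$ with probability $1-O(e^{-\sqrt\ell})$.

Consider the measure $\P\otimes\mu$ on the pairs $(S,\omega)$ for which $\omega$ meets $\gamma$.
Let $w$ be the first vertex along $\gamma$ that lies on $\omega$. There are three legs from $w$ to the boundary:
the part of $S$ after its last visit to $w$, the part of $\omega$ after its last visit to $w$,
and the reversal of the part of $\omega$ before its first visit to $w$.
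After its first step, each leg avoids the part of $\gamma$ from $o$ to $w$.
Permuting the legs therefore leaves that part of $\gamma$ unchanged and produces a pair with the same vertex $w$ and the same weight.
This is a measure preserving action of the symmetric group on three letters.

Define the \emph{size} of a pair as the diameter of the union of $\omega$ and the leg of $S$. It is invariant under the action.
If the size lies in $J_j$, then $w$ is within distance $d_j$ of $U^c$, so the action also fixes $S$ up to time $\sigma(d_j)$.
Let $M_j$ be the conditional mass, given $\F_j$, of the pairs with size in $J_j$.
The excursions that start at $e$ have mass $1$, so by symmetry the pairs in which two legs end at the same edge have mass at most $3$.
Among the other pairs, all six orders of the three end edges have the same mass.
Hence the pairs in which $\omega$ starts after $e$ have mass $M_j/2+O(1)$,
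and those in which $e$ is strictly between the ends of $\omega$ have mass $M_j/3+O(1)$.

Using $\diam\omega$ in place of the size changes these masses by $O(\log b)$.
To see this, let $r$ be an endpoint of $J_j$.
The pairs with $r/b<\diam\omega\le r$ have conditional mass $O(\log b)$ by Lemma~\ref{lem:crude}(b).
If $\diam\omega\le r/b$ and the size exceeds $r$, then $S$ travels distance $r/4$ after time $\sigma(r/b)$.
This has conditional probability $O(b^{-1/2})$, so such pairs have mass $O(b^{-1/4}\ell)$ by the Cauchy--Schwarz inequality. We conclude that
\begin{equation}\label{threehalves}
\E[Y_j\,|\,\F_j]=\tfrac32\,\E\left[\mu(\diam\omega\in J_j,\ \omega\mbox{ meets }\gamma,\ e\mbox{ is between its ends})\,\big|\,\F_j\right]+O(\log b).
\end{equation}

An excursion with diameter in $J_j$ that meets $\Gamma$ lies in $B(q,d_j)$, which the walk from $z_j$ reaches with probability $O(b^{-1/2})$.
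Such excursions contribute $o(1)$ both to \eqref{threehalves} and to the integral of $\theta_{z_j}$ over the excursions with diameter in $J_j$.
If $\omega$ avoids $\Gamma$, then the edges between its ends form the arc that it cuts off from $o$, and hence from $z_j$.
The conditional probability that $e$ is in this arc is $\theta_{z_j}(\omega)$, and on that event $\omega$ meets $\gamma$.
Now Lemma~\ref{lem:makarov} gives \eqref{condmean}.

\emph{Step 2: $Y_j$ is almost determined by $\F_{j+1}$.}
Write $d=d_{j+1}$. Take two conditionally independent continuations of $S$ after time $\sigma(d)$.
They give rise to $\gamma,e,Y_j$ and to $\wt\gamma,\wt e,\wt Y_j$.
Let $\sigma'=\sigma(b^2d)$ and $B=B(S_{\sigma'},2b^3d)$.
By (F1), with probability $1-O(b^{-1/2})$ both walks stay in $B$ after time $\sigma'$,
and both continuations avoid $\Gamma$ and stay within distance $2bd$ of $U^c$.

On this event the continuations avoid $S[0,\sigma')$.
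They can erase only vertices that were visited after time $\sigma'$, so $\gamma$ and $\wt\gamma$ agree outside $B$.
Let $\omega$ be an excursion that avoids $B$ and meets $\gamma$.
Then it meets $S[0,\sigma')$, so its starting edge is joined to $o$ by a path that avoids both continuations.
The continuations form a path from $e$ to $\wt e$ that avoids $\Gamma$.
Hence the starting edge of $\omega$ is not between $e$ and $\wt e$, and $\omega$ contributes equally to $Y_j$ and $\wt Y_j$.
By Lemma~\ref{lem:crude}(a), the excursions with diameter in $J_j$ that meet $B$ have mass $O(1/b)$.
Using \eqref{Lp} on the exceptional event, we get
\begin{equation}\label{adapted}
\E\big|Y_j-\E[Y_j\,|\,\F_{j+1}]\big|\le\E|Y_j-\wt Y_j|\le Cb^{-1/4}\ell.
\end{equation}

\emph{Step 3: concentration.}
The variables $\E[Y_j\,|\,\F_{j+1}]-\E[Y_j\,|\,\F_j]$ are martingale differences.
By Burkholder's inequality and \eqref{Lp}, their sum has $L^p$ norm at most $C_p\sqrt m\,\ell^{1/2}\le C_p\ell^{3/4}$.
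The lemma follows from \eqref{Lp}, \eqref{condmean}, \eqref{adapted} and Markov's inequality with $p=40$.
\end{proof}

\subsection{The first entrance}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
For a two-component forest, call a boundary edge $u$ an \emph{entrance} if $u^+\in\mathcal C$, and let $\mathcal E$ be the set of entrances.
Deleting the edge $e$ is a bijection from spanning trees to forests with a marked entrance.
In this way $\mathcal E$ is also defined under $\P$.
Let $F_A$ be the event that $e$ is the first element of $\mathcal E\cap A$.
By Lemma~\ref{lem:forest} and the bijection,
\begin{equation}\label{first}
\begin{aligned}
g(A)&=\M(\mathcal E\cap A\ne\emptyset)=\P(F_A),\\
\E\big[|\mathcal E\cap A^*|;F_A\big]&=\M\big[|\mathcal E\cap A^*|;\mathcal E\cap A\ne\emptyset\big]\le h(A^*).
\end{aligned}
\end{equation}
The inequality is an equality when $A$ consists of all boundary edges.

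Reveal $\gamma$, and then the branches of $u^+$ for all $u\in A$ with $u<e$.
This determines $F_A$, which occurs if $e\in A$ and none of these branches meets $\gamma$.
On $F_A$, the conditional probability that an edge $v>e$ is an entrance
is the probability that the walk from $v^+$ hits $\gamma$ before it hits $U^c$ or another revealed branch.

If $A$ consists of all boundary edges, we obtain from Lemma~\ref{lem:conc} and $\E H^2\le C\ell^2$ that
\begin{equation}
1=\E\big[|\mathcal E|;F_A\big]\le\E[1+H;F_A]\le\left(1+(1+\kappa)\tfrac3\pi\ell\right)g(A)+O(\ell^{-4}).
\end{equation}
This is the lower bound on $g(A)$.

For the upper bound let $A$ be arbitrary and put $r_2=ne^{-\sqrt\ell/2}$. Let $\mathcal G$ be the event that the following three conditions hold:
\begin{itemize}
\item $H'\ge(1-\kappa)\frac3\pi\ell$;
\item $B(e,r_2)$ is disjoint from $\Gamma$;
\item no revealed branch that avoids $\gamma$ meets both $B(e,r_1)$ and $B(e,r_2)^c$.
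\end{itemize}
The first condition fails with probability $O(\ell^{-10})$ by Lemma~\ref{lem:conc}, and the second with probability $O((r_2/n)^{1/2})$ by (F1).
Given $\gamma$, a branch from $u^+$ that avoids $\gamma$ is contained in the excursion from $u$ that generates it.
By a union bound and Lemma~\ref{lem:crude}(a), the third condition fails with probability $O((r_1/r_2)^{1/2})$.
Thus $\P(\mathcal G^c)=O(\ell^{-10})$.

On $F_A\cap\mathcal G$, every excursion counted in $H'$ hits $\gamma$ before any other revealed branch.
Otherwise its initial part and that branch would contain a path that avoids $\gamma$ and joins an edge $v>e$ to an edge $u<e$.
This path would have to meet $\Gamma$, which the last two conditions rule out.
The excursions counted in $H'$ start in $A^*$, because $e\in A$.
So on $F_A\cap\mathcal G$ the conditional mean of $|\mathcal E\cap A^*|$ is at least $H'$. By \eqref{first},
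\begin{equation}
h(A^*)\ge(1-\kappa)\tfrac3\pi\ell\left(g(A)-O(\ell^{-10})\right).
\end{equation}
Since $\kappa>0$ was arbitrary, the proposition follows.
\end{proof}

\begin{thebibliography}{KKMT26b}

\bibitem[BGW26]{BGW26}
J.~Borga, E.~Gwynne, and Y.~Wang.
Directed distances in spanning-tree-decorated planar maps: exact exponent, scaling limit and universality.
\emph{arXiv:2609.22514}, 2026.

\bibitem[BLR20]{BLR20}
N.~Berestycki, B.~Laslier, and G.~Ray.
Dimers and imaginary geometry.
\emph{Ann. Probab.}, 48(1):1--52, 2020.

\bibitem[DZ24]{DZ24}
D.~Dauvergne and L.~Zhang.
Characterization of the directed landscape from the KPZ fixed point.
\emph{arXiv:2412.13032}, 2024.

\bibitem[Fom01]{F01}
S.~Fomin.
Loop-erased walks and total positivity.
\emph{Trans. Amer. Math. Soc.}, 353(9):3563--3583, 2001.

\bibitem[KKMT26a]{KKMT1}
E.~Kammerer, K.~Kavvadias, J.~Miller, and Y.~Tian.
The conformally invariant metric on $\CLE_4$ I: subsequential limits of the non-simple CLE graph metric.
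\emph{arXiv:2609.04138}, 2026.

\bibitem[KKMT26b]{KKMT3}
E.~Kammerer, K.~Kavvadias, J.~Miller, and Y.~Tian.
The conformally invariant metric on $\CLE_4$ III: uniqueness.
\emph{arXiv:2609.04140}, 2026.

\bibitem[KL05]{KL05}
M.~J. Kozdron and G.~F. Lawler.
Estimates of random walk exit probabilities and application to loop-erased random walk.
\emph{Electron. J. Probab.}, 10:1442--1467, 2005.

\bibitem[Law93]{L93}
G.~F. Lawler.
A discrete analogue of a theorem of Makarov.
\emph{Combin. Probab. Comput.}, 2(2):181--199, 1993.

\bibitem[LL10]{LL10}
G.~F. Lawler and V.~Limic.
\emph{Random Walk: A Modern Introduction}.
Cambridge University Press, 2010.

\bibitem[LPP99]{LPP99}
R.~Lyons, R.~Pemantle, and Y.~Peres.
Resistance bounds for first-passage percolation and maximum flow.
\emph{J. Combin. Theory Ser. A}, 86(1):158--168, 1999.

\bibitem[LSW04]{LSW04}
G.~F. Lawler, O.~Schramm, and W.~Werner.
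Conformal invariance of planar loop-erased random walks and uniform spanning trees.
\emph{Ann. Probab.}, 32(1B):939--995, 2004.

\bibitem[LW18]{LW18}
T.~Lupu and W.~Werner.
The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph.
\emph{Probab. Theory Related Fields}, 171:775--818, 2018.

\bibitem[Mak85]{M85}
N.~G. Makarov.
On the distortion of boundary sets under conformal mappings.
\emph{Proc. London Math. Soc.}, 51(2):369--384, 1985.

\bibitem[Pom92]{P92}
Ch.~Pommerenke.
\emph{Boundary Behaviour of Conformal Maps}.
Springer, 1992.

\bibitem[RVV26]{RVV26}
J.~Ransford, B.~Vet\H o, and B.~Vir\'ag.
The dynamical Sepp\"al\"ainen--Johansson model and the Brownian web landscape.
\emph{arXiv:2611.16599}, 2026.

\bibitem[Sch00]{S00}
O.~Schramm.
Scaling limits of loop-erased random walks and uniform spanning trees.
\emph{Israel J. Math.}, 118:221--288, 2000.

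\bibitem[SSW09]{SSW09}
O.~Schramm, S.~Sheffield, and D.~B. Wilson.
Conformal radii for conformal loop ensembles.
\emph{Comm. Math. Phys.}, 288(1):43--53, 2009.

\bibitem[SW05]{SW05}
O.~Schramm and D.~B. Wilson.
SLE coordinate changes.
\emph{New York J. Math.}, 11:659--669, 2005.

\bibitem[VV23]{VV}
B.~Vet\H o and B.~Vir\'ag.
The geometry of coalescing random walks, the Brownian web distance and KPZ universality.
\emph{arXiv preprint}, 2023.

\bibitem[Wil96]{W96}
D.~B. Wilson.
Generating random spanning trees more quickly than the cover time.
In \emph{Proceedings of the 28th ACM Symposium on Theory of Computing}, pages 296--303, 1996.

\bibitem[WW13]{WW13}
W.~Werner and H.~Wu.
On conformally invariant CLE explorations.
\emph{Comm. Math. Phys.}, 320(3):637--661, 2013.

\end{thebibliography}
\end{document}
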